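\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\ZZ}{\mathsf Z}
\newcommand{\tG}{\widetilde\Gamma}

\title{Sets of $p$ points that miss many directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for large primes $p$, a set of $p$ points in $\mathbb F_p^2$ which leaves at least $\varepsilon p$ directions undetermined is invariant under a group of homotheties of index at most $1/\varepsilon$ in $\mathbb F_p^\times$. This solves R\'edei's direction problem over large prime fields up to $(1-\varepsilon)p$ directions. The previous classification, due to G\'acs, stops at $2p/3$. A weaker structure theorem holds as soon as $Cp^{7/8}$ directions are undetermined. The proof starts from a characteristic $p$ version of the polynomial multiplier in Cohen's fractal uncertainty principle.
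\end{abstract}

\maketitle

\section{Introduction}

\subsection{R\'edei's problem}
Let $p$ be a prime and let $U\subset\F^2$ have exactly $p$ points. A direction is \textit{determined} by $U$ if some line in that direction contains two points of $U$, and is \textit{missed} otherwise. We write $N$ for the number of determined directions and $M=p+1-N$ for the number of missed ones. Since $|U|=p$,
\begin{equation}\label{eq:one_point}
\text{every line in a missed direction contains exactly one point of }U.
\end{equation}
R\'edei's problem asks which values of $N$ occur, and which sets attain them.

A line has $N=1$. R\'edei and Megyesi \cite{Redei} proved that every other set has $N\ge(p+3)/2$. Lov\'asz and Schrijver \cite{LS} showed that equality holds only for the affine images of the graph of $x^{(p+1)/2}$. G\'acs \cite{Gacs} then found a second gap: all remaining sets have $N>2(p-1)/3$. These thresholds come from examples of Megyesi. If $H\le\F^\times$ is the subgroup of index $L\geq2$, then
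\begin{equation}\label{eq:megyesi}
\{(0,0)\}\cup\{(t,0):t\in H\}\cup\{(0,t):t\in\F^\times\setminus H\}
\end{equation}
misses exactly $(p-1)/L$ directions.

To our knowledge there is no classification beyond G\'acs's threshold. The closest work is by Ball and G\'acs \cite{BG}. They proved that when $M$ is larger than about $2\sqrt p$, every line meets $U$ in either few or many points. They also conjectured that $U$ lies on a curve of degree $t-1$ when $M$ is larger than about $p/t+t$, and proved this for $t=2,3$.

\subsection{Sets missing many directions}
We show that the symmetry of Megyesi's examples is the only reason for a set to miss a positive proportion of the directions.

\begin{definition}
Let $L$ divide $p-1$ and let $H\le\F^\times$ have index $L$. A set $U$ of $p$ points is \textit{cyclotomic of index $L$} if, for some $o\in U$, it is invariant under the maps $u\mapsto o+t(u-o)$, $t\in H$.
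\end{definition}

Such a set consists of $o$ and $L$ further orbits. Collecting the orbits that lie on the same line through $o$, we can write
\begin{equation}\label{eq:star}
U=\{o\}\cup\bigcup_{j=1}^n(o+A_jv_j),\qquad \emptyset\ne A_j\subset\F^\times,
\end{equation}
with $n\le L$ pairwise nonparallel vectors $v_j$. Each $A_j$ is a union of cosets of $H$. Its image $\bar A_j$ in the cyclic group $G=\F^\times/H$ satisfies $\sum_j|\bar A_j|=L$. For any family of nonempty subsets of a cyclic group $G$ with total size $|G|$, we define the \textit{tiling probability}
\[
\delta=|G|^{-n}\,\#\{(s_1,\dots,s_n)\in G^n:\ s_1\bar A_1,\dots,s_n\bar A_n\text{ partition }G\}.
\]

\begin{theorem}\label{thm:main}
Let $\varepsilon>0$ and $p\ge p_0(\varepsilon)$. Every set of $p$ points in $\F^2$ with $M\ge\varepsilon p$ is cyclotomic of index at most $1/\varepsilon$. Conversely, a cyclotomic set of index $L$ and tiling probability $\delta$ has
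\begin{equation}\label{eq:count}
M=\delta p+O_L(\sqrt p).
\end{equation}
\end{theorem}

The bound $1/\varepsilon$ is sharp by (\ref{eq:megyesi}). The new part of the theorem is the first sentence. Formula (\ref{eq:count}) is a standard character sum computation, of the kind used for permutation polynomials in \cite{CW,MZ}. For each $\varepsilon$, Theorem \ref{thm:main} turns R\'edei's problem into a finite enumeration in cyclic groups of order at most $1/\varepsilon$. The first cases are as follows.

\begin{corollary}\label{cor:list}
Let $p$ be sufficiently large and suppose $N\le0.79p$. Then one of the following holds.
\begin{itemize}
\item $U$ is a line and $N=1$.
\item $U$ lies on two lines, is cyclotomic of index $L\in\{2,3,4\}$, and has exactly $N=p+1-(p-1)/L$.
\item $U$ lies on three lines, is cyclotomic of index $3$, and has $N=\frac79p+O(\sqrt p)$.
\end{itemize}
Moreover, the possible limits of $N/p$ as $p\to\infty$ are exactly the numbers $1-\delta$ with $\delta$ a tiling probability. They accumulate only at $1$, and the smallest are
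\[
0,\quad\tfrac12,\quad\tfrac23,\quad\tfrac34,\quad\tfrac79,\quad\tfrac45.
\]
\end{corollary}

We deduce Theorem \ref{thm:main} from a statement which allows $M$ to be smaller than $p$ by a power.

\begin{theorem}\label{thm:power}
There is an absolute constant $C$ with the following property. Let $U\subset\F^2$ be a set of $p$ points, not a line, with $M\ge Cp^{7/8}$. Then $U$ has the form (\ref{eq:star}) with $n\le(p-1)/M$, and each indicator function $1_{A_j}$ is a linear combination of multiplicative characters of order at most $(p-1)/M$.
\end{theorem}

For example, suppose $p$ is large and $(p-1)/2$ is prime. Then only characters of order $1$ and $2$ are available, so every set other than a line or a Lov\'asz--Schrijver set determines $p-O(p^{7/8})$ directions.

\subsection{Sketch of the argument}
A direction is missed exactly when the Fourier transform of $1_U$ vanishes at the nonzero points of the dual line. So R\'edei's problem is a question about uncertainty in the plane, and we attack it with the method of Cohen \cite{Cohen}. For $S\subset(\Z/q\Z)^2$, Cohen builds a trigonometric polynomial of degree $O(|S|^{1/2})$ which removes all of $S$ except a nonempty part of one line. He finds it by repeatedly factoring a polynomial of least degree through the set. Multiplying by it barely moves the Fourier support, and this proves a fractal uncertainty principle. The method was recently extended to higher dimensions by Li and Zhang \cite{LZ}.

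We run this construction over $\Fbar$. The role of a gap in the Fourier support is played by the fact that every polynomial of degree less than $M$ sums to zero over $U$. In particular, no multiplier of degree less than $M$ can isolate a point of $U$. Cohen's recursion must therefore stop on a curve of low degree containing many points, and it follows that $U$ lies on a curve of degree $O(p/M)$.

Cohen rules out curves other than lines with the theorem of Ruppert and Beukers--Smyth on roots of unity. That theorem has no counterpart here, since a conic already has about $p$ points. Instead, suppose a nonlinear curve $\Gamma$ contains many points of $U$. By (\ref{eq:one_point}), a point of $\Gamma\setminus U$ is joined to $M$ points of $U$ by lines in missed directions, while a point of $\Gamma\cap U$ is joined to none. Thus $\Gamma$ is seen from $U$ too rarely in the missed directions. We show that the radial projections of $\Gamma$ from two points of $U$ are almost always uncorrelated, which makes such a bias impossible.

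Now $U$ lies on a few lines. A third moment computation shows that they are concurrent, and reducing a matrix of roots of unity modulo $p$ bounds the orders of the characters that occur.

\subsection{An application to permutation polynomials}
The graph of $f:\F\to\F$ misses the slope $-c$ if and only if $f(x)+cx$ is a permutation. Theorem \ref{thm:main} therefore describes the functions with many linear perturbations that are permutations.

\begin{corollary}\label{cor:perm}
Let $p\ge p_0(\varepsilon)$, and suppose $f(x)+cx$ permutes $\F$ for at least $\varepsilon p$ values of $c$. Then there are $a\in\F$, a divisor $L\le1/\varepsilon$ of $p-1$, and a polynomial $Q$ of degree less than $L$ such that
\[
f(a+x)=f(a)+x\,Q\bigl(x^{(p-1)/L}\bigr)\qquad\text{for all }x\in\F.
\]
\end{corollary}

Indeed, if the graph is cyclotomic about $(a,f(a))$, then $(f(a+x)-f(a))/x$ is constant on the cosets of $H$. It is therefore a function of $x^{(p-1)/L}$, which takes $L$ values.

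\subsection{Organization}
In \S\ref{sec:multiplier} we construct the multiplier and place $U$ on a curve of low degree. In \S\ref{sec:structure} we prove Theorem \ref{thm:power}, assuming the main Lemma \ref{lem:main} on radial projections, which is proved in \S\ref{sec:main_lemma}. In \S\ref{sec:loose} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:list}. Constants in $O(\cdot)$ and $\lesssim$ are absolute unless a subscript says otherwise.

\section{The multiplier argument}\label{sec:multiplier}
Degrees are total degrees, and irreducible means irreducible over $\Fbar$. We write $\ZZ(F)$ for the zero set of $F$. Assume $U$ is not a line, so that $N\ge3$ and $M\le p-2$. Choose coordinates in which the vertical direction is determined. The missed directions then form a set of slopes $\mc M\subset\F$, and $y-mx$ maps $U$ bijectively onto $\F$ for each $m\in\mc M$.

The following identity is classical, see \cite{LS,BG}.

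\begin{lemma}\label{lem:moments}
If $h\in\Fbar[x,y]$ has degree less than $M$, then $\sum_{u\in U}h(u)=0$.
\end{lemma}
\begin{proof}
Let $0\le j<M$. For $m\in\mc M$,
\[
\sum_{(x,y)\in U}(y-mx)^j=\sum_{t\in\F}t^j=0.
\]
The left side is a polynomial in $m$ of degree at most $j$ with $M$ roots, so all its coefficients vanish. The binomial coefficients $\binom ji$ are nonzero modulo $p$. Hence $\sum_Ux^iy^{j-i}=0$ for $0\le i\le j$.
\end{proof}

Here is the multiplier. The induction, and its first case, are taken from \cite[\S4]{Cohen}.

\begin{lemma}\label{lem:multiplier}
Let $S\subset\Fbar^2$ be finite and nonempty. There are an irreducible curve $\Gamma$ and a polynomial $h$, nonzero at exactly one point of $S$, such that
\[
\deg h\le5|S|^{1/2}+\frac{|S\cap\Gamma|}{\deg\Gamma}.
\]
\end{lemma}
\begin{proof}
We induct on $|S|$. Let $F$ be a nonzero polynomial of least degree $d$ vanishing on $S$. Counting coefficients gives $d\le(2|S|)^{1/2}$.

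\par\textbf{Case 1:} $F=F_1F_2$ with both factors nonconstant.
The sets $S\setminus\ZZ(F_1)$ and $S\setminus\ZZ(F_2)$ are disjoint, and both are nonempty because $d$ is minimal. We may assume that $S'=S\setminus\ZZ(F_1)$ has at most $|S|/2$ points. Take $\Gamma$ and $h'$ for $S'$, and put $h=F_1h'$. The degree bound holds because $\sqrt2+5/\sqrt2<5$.

\par\textbf{Case 2:} $F$ is irreducible.
Let $\Gamma=\ZZ(F)$ and $t=\lfloor|S|/d\rfloor+d$. The polynomials of degree at most $t$, taken modulo $F$, form a space of dimension
\[
\binom{t+2}2-\binom{t-d+2}2=d(t+1)-\binom d2>|S|.
\]
So some polynomial $F'$, of degree $1\le d'\le t$ and coprime to $F$, vanishes on $S$. We claim that any point of $S$ can be isolated by a polynomial of degree at most $d+d'-2$. This is enough, since $d+d'-2\le|S|/d+2d$ and $2d\le5|S|^{1/2}$.

After homogenizing, the claim is invariant under projective transformations. So we may assume that the projective curves $F=0$ and $F'=0$ do not meet on the line at infinity. The top degree parts of $F$ and $F'$ are then coprime binary forms. Their Sylvester matrix is invertible, so they generate every form of degree at least $d+d'-1$. Consequently every polynomial is congruent modulo $(F,F')$ to one of degree at most $d+d'-2$. Apply this to any polynomial which isolates the chosen point.
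\end{proof}

\begin{proposition}\label{prop:curves}
Suppose $M>7\sqrt p$. There are distinct irreducible curves $\Gamma_1,\dots,\Gamma_n$ defined over $\F$, of degrees $d_1,\dots,d_n$, such that the sets
\[
U_i=(U\cap\Gamma_i)\setminus(\Gamma_1\cup\dots\cup\Gamma_{i-1})
\]
partition $U$ and satisfy $|U_i|\ge d_i(M-6\sqrt p)$. In particular,
\[
d_1+\dots+d_n\le\frac p{M-6\sqrt p}<\sqrt p.
\]
\end{proposition}
\begin{proof}
Suppose that $\Gamma_j=\ZZ(F_j)$ has been found for each $j<i$, with the stated lower bound on $|U_j|$. Summing these bounds gives $\sum_{j<i}d_j<\sqrt p$. If these curves do not cover $U$, apply Lemma \ref{lem:multiplier} to the remaining points to get $\Gamma_i$ and $h$. The product $hF_1\cdots F_{i-1}$ is nonzero at exactly one point of $U$. By Lemma \ref{lem:moments} its degree is at least $M$, so
\[
M\le\sqrt p+5\sqrt p+|U_i|/d_i.
\]
This is the required bound on $|U_i|$. In particular $U_i$ is nonempty, so $\Gamma_i$ is a new curve and the process terminates.

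Finally, $|U_i|>d_i\sqrt p>d_i^2$. The Frobenius conjugate of $\Gamma_i$ also contains $U_i$, so it equals $\Gamma_i$ by B\'ezout's theorem. Thus $\Gamma_i$ is defined over $\F$.
\end{proof}

\begin{remark}
Lemma \ref{lem:moments} is a Cayley--Bacharach condition. The principle that such conditions force points onto curves of low degree is known in algebraic geometry, see Ellia and Peskine \cite{EP}. Proposition \ref{prop:curves} gives the curve predicted by Ball and G\'acs, at the cost of an extra $O(\sqrt p)$ in the hypothesis. Moments alone cannot show that the curves are lines: every polynomial of degree less than $(p-1)/2$ sums to zero over the parabola $y=x^2$.
\end{remark}

\section{The structure argument}\label{sec:structure}
Let $\Gamma$ be an irreducible plane curve of degree $d\ge2$ defined over $\F$, and let $\tG$ be its smooth projective model. The \textit{radial projection} from $u=(u_1,u_2)\in\F^2$ is the nonconstant map
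\[
\varphi_u=\frac{y-u_2}{x-u_1}:\ \tG\to\PP^1.
\]
For $m\in\PP^1(\F)$ put
\[
r_u(m)=\#\{P\in\tG(\F):\varphi_u(P)=m\}.
\]
The average of $r_u$ is close to $1$. The main lemma gives cancellation when the functions $r_u-1$ are summed over $u$.

\begin{lemma}\label{lem:main}
Let $\mc C$ be a reduced affine plane curve of degree $D\le p^{1/6}$ having $\Gamma$ as a component. If $U\subset\mc C\cap\F^2$ and $|U|\le p$, then
\[
\sum_{m\in\PP^1(\F)}\Bigl(\sum_{u\in U}(r_u(m)-1)\Bigr)^2\lesssim d^3p^{5/2}.
\]
\end{lemma}

For the rest of this section $U$ is as in Theorem \ref{thm:power}, with $C$ large. This forces $p\ge C^8$. Put $K=p/M$, and take $\Gamma_i$ and $U_i$ from Proposition \ref{prop:curves}. We have
\begin{equation}\label{eq:sizes}
1\le K\le p^{1/8}/C,\qquad|U_i|\ge d_iM/2,\qquad\sum_id_i\le2K.
\end{equation}

\subsection{Some useful estimates}
We use three published results. Multiplicative characters, including the principal one, are extended by $\chi(0)=0$.

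\begin{itemize}
\item \textit{Weil's bound for curves}, in the form of Aubry and Perret \cite{AP}. A geometrically integral projective curve $Y$ over $\F$, possibly singular, with arithmetic genus $p_a(Y)$ satisfies
\begin{equation}\label{eq:weil_curve}
\bigl|\#Y(\F)-p-1\bigr|\le2p_a(Y)\sqrt p.
\end{equation}
In particular $\#\tG(\F)=p+O(d^2\sqrt p)$.

\item \textit{Weil's bound for character sums} \cite{Weil}. Let $t_1,\dots,t_s\in\F$ be distinct. If $a\in\F$ is nonzero or some $\chi_i$ is nonprincipal, then
\begin{equation}\label{eq:weil_char}
\Bigl|\sum_{t\in\F}\chi_1(t-t_1)\cdots\chi_s(t-t_s)e^{2\pi iat/p}\Bigr|\lesssim s\sqrt p.
\end{equation}

\item \textit{The uncertainty principle in $\F$}, a consequence of Chebotarev's theorem \cite{TaoUP}. If a nonzero function $\F\to\C$ is supported on $n$ points, then its Fourier transform has at most $n-1$ zeros.
\end{itemize}

\subsection{The curves are lines}

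\begin{proposition}\label{prop:lines}
Every $\Gamma_i$ is a line.
\end{proposition}
\begin{proof}
Suppose $\Gamma=\Gamma_i$ has degree $d\ge2$. We have
\[
\sum_{u\in U}\sum_{m\in\mc M}r_u(m)=\sum_{P\in\tG(\F)}\#\{u\in U:\varphi_u(P)\in\mc M\}.
\]
By (\ref{eq:one_point}), the summand on the right is $M$ when $P$ lies over an affine point outside $U$. It is at most $1$ when $P$ lies over a point of $U$, since $u$ must then be that point. There are at least $|U_i|-d^2$ points $P$ of the second kind, because $\Gamma$ has at most $d^2$ singular points. At most $d$ points $P$ lie at infinity, and each contributes at most $p$. Using (\ref{eq:weil_curve}) and then (\ref{eq:sizes}),
\[
\sum_{m\in\mc M}\sum_{u\in U}(r_u(m)-1)\le-M|U_i|+O(Md^2\sqrt p+dp)\le-\frac{dM^2}4.
\]
Apply Cauchy--Schwarz in $m$, followed by Lemma \ref{lem:main} with $\mc C=\bigcup_j\Gamma_j$. We get $d^2M^4\lesssim Md^3p^{5/2}$. Since $d\le2p/M$, this gives $M^4\lesssim p^{7/2}$, which is false when $C$ is large.
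\end{proof}

\subsection{The lines are concurrent}
There are $n\ge2$ lines $\Gamma_j$, and the direction of each is determined by $U$. We choose coordinates so that $\Gamma_1=\{x=0\}$. Recall that $U_1=U\cap\Gamma_1$.

\begin{proposition}\label{prop:concurrent}
The lines $\Gamma_1,\dots,\Gamma_n$ pass through a common point $o\in U$.
\end{proposition}
\begin{proof}
For $j\ge2$ and $t\in\F$ define
\[
g_j(t)=\frac1M\,\#\{(m,(x,y))\in\mc M\times U_j:\ y-mx=t\}.
\]
Writing $\E$ for the average over $t\in\F$, we have $\E g_j=|U_j|/p$. By (\ref{eq:one_point}),
\begin{equation}\label{eq:zero_one}
\sum_{j\ge2}g_j(t)=\begin{cases}0&(0,t)\in U,\\1&(0,t)\notin U.\end{cases}
\end{equation}

If $\Gamma_j$ has equation $y=\sigma_jx+t_j$, then on $U_j$ we have $y-mx=t_j+(\sigma_j-m)x$, with both $\sigma_j-m$ and $x$ nonzero. So $Mg_j(t_j+\cdot)$ is the multiplicative convolution of two subsets of $\F^\times$, of sizes $M$ and $|U_j|$. Hence $g_j$ is a linear combination of the functions $\chi(t-t_j)$, which we call \textit{characters centered at $t_j$}. If $\Gamma_j$ is vertical, we put $t_j=\infty$. In this case $Mg_j$ is the additive convolution of two sets of the same sizes, and we call the additive characters \textit{centered at $\infty$}. In both cases, Cauchy--Schwarz and Parseval bound the sum of the absolute values of the coefficients of $g_j$ by
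\begin{equation}\label{eq:wiener}
(|U_j|/M)^{1/2}\le2|U_j|/M=2K\,\E g_j.
\end{equation}

Suppose the centers $t_j$ are not all equal, and set
\[
g=\sum_{t_j=t_2}g_j,\qquad h=\sum_{t_j\ne t_2}g_j,\qquad\alpha=\E g>0,\qquad\beta=\E h>0.
\]
Put $\eta=K^3p^{-1/2}$. We claim that
\begin{equation}\label{eq:independent}
\E[g^ah^b]=\E[g^a]\,\E[h^b]+O(\eta\alpha\beta)\qquad\text{for }(a,b)=(1,1),(2,1),(1,2).
\end{equation}
Indeed, $g^a$ is a combination of characters $\xi$ centered at $t_2$, and $h^b$ is a combination of products $\xi'$ of at most two characters centered elsewhere. If $\xi$ is principal, then $\E[\xi\xi']=\E\xi\,\E\xi'+O(1/p)$. If not, then $\E\xi=0$ and $\E[\xi\xi']=O(p^{-1/2})$ by (\ref{eq:weil_char}). By (\ref{eq:wiener}) the total error is $O((K\alpha)^a(K\beta)^bp^{-1/2})$. Since $\alpha,\beta\le1$, this proves (\ref{eq:independent}).

The functions $g,h$ are nonnegative, and $g+h$ takes only the values $0$ and $1$ by (\ref{eq:zero_one}). Therefore
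\[
g^2=g-gh,\qquad h^2=h-gh,\qquad gh=g^2h+gh^2.
\]
The first two identities and (\ref{eq:independent}) give
\[
\E g^2=\alpha(1-\beta+O(\eta)),\qquad\E h^2=\beta(1-\alpha+O(\eta)).
\]
Averaging the third identity and using (\ref{eq:independent}) again, we find
\[
\alpha\beta=\alpha\beta(1-\beta)+\alpha\beta(1-\alpha)+O(\eta\alpha\beta).
\]
Thus $1-\alpha-\beta=O(\eta)$. On the other hand $1-\alpha-\beta=|U_1|/p\ge1/(2K)$. So $K^4\gtrsim\sqrt p$, contradicting (\ref{eq:sizes}).

All the $t_j$ are therefore equal. Suppose they equal $\infty$, so that $\Gamma_j=\{x=a_j\}$ for every $j\geq1$. With $\zeta=e^{2\pi i/p}$, we have for each $m\in\mc M$
\[
0=\sum_{(x,y)\in U}\zeta^{y-mx}=\sum_{j=1}^nc_j\zeta^{-ma_j},\qquad c_j=\sum_{(a_j,y)\in U_j}\zeta^y.
\]
Each $c_j$ is nonzero because $0<|U_j|<p$. The uncertainty principle gives $M\le n-1$, again contradicting (\ref{eq:sizes}).

So the lines meet at a point $o\in\F^2$. A line through $o$ with slope in $\mc M$ meets $\bigcup_j\Gamma_j$ only at $o$, and hence $o\in U$ by (\ref{eq:one_point}).
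\end{proof}

\subsection{Proof of Theorem \ref{thm:power} assuming Lemma \ref{lem:main}}
By Propositions \ref{prop:lines} and \ref{prop:concurrent}, $U$ has the form (\ref{eq:star}) with $n\le2K$. In particular $n^2<M$. Translate $o$ to the origin, write $v_j=(x_j,y_j)$, and put
\begin{equation}\label{eq:lambda}
\lambda_j(m)=y_j-mx_j.
\end{equation}
These polynomials in $m$ are pairwise nonproportional. For $m\in\mc M$ the sets $\lambda_j(m)A_j$ partition $\F^\times$. So every nonprincipal character $\chi$ satisfies
\begin{equation}\label{eq:relation}
\sum_{j=1}^nc_j(\chi)\,\chi(\lambda_j(m))=0\quad(m\in\mc M),\qquad c_j(\chi)=\sum_{t\in A_j}\chi(t).
\end{equation}

Suppose $\chi$ has order $k>1$ and some $c_j(\chi)$ is nonzero. Put $q=(p-1)/k$. We must show that $q\ge M$. By (\ref{eq:relation}), all $n\times n$ minors of the $M\times n$ matrix $(\chi(\lambda_j(m)))$ vanish in $\Z[e^{2\pi i/k}]$. If $w$ generates $\F^\times$, then $w^q$ and $w^{-q}$ have order $k$, so they are roots of the $k$th cyclotomic polynomial. For either sign there is therefore a ring homomorphism $\Z[e^{2\pi i/k}]\to\F$ taking $\chi(t)$ to $t^{\pm q}$ for all $t\in\F^\times$. Hence both matrices
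\[
\bigl(\lambda_j(m)^q\bigr)_{m\in\mc M,\,j\le n}\qquad\text{and}\qquad\bigl(\lambda_j(m)^{-q}\bigr)_{m\in\mc M,\,j\le n}
\]
have rank less than $n$ over $\F$.

\par\textbf{Case 1:} $q<n$.
The rational functions $\lambda_j^{-q}$ are linearly independent, since at most one is constant and the others have distinct poles. A nontrivial combination of them has at most $nq<M$ zeros. This contradicts the rank bound for the second matrix.

\par\textbf{Case 2:} $q\ge n$.
Since $q<p$, the binomial coefficients $\binom qi$ are nonzero in $\F$. The polynomials $\lambda_j^q$ are then linearly independent by a Vandermonde determinant. The rank bound for the first matrix gives a nonzero polynomial of degree at most $q$ vanishing on $\mc M$. Thus $q\ge M$.

This proves the assertion about characters. To bound $n$, let $\omega$ be a character of order $p-1$. For $1\le i<M$ the character $\omega^i$ has order greater than $(p-1)/M$, so $c_j(\omega^i)=0$. Applying the homomorphism with $\omega(t)\mapsto t$, we get
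\[
\sum_{t\in A_j}t^i=0\qquad\text{for }1\le i<M.
\]
The square matrix $(t^i)$, with $t\in A_j$ and $1\le i\le|A_j|$, is invertible. Hence $|A_j|\ge M$, and summing over $j$ gives $nM\le p-1$. \qed

\section{Proof of the main Lemma}\label{sec:main_lemma}
The correlation of $r_u$ with $r_{u'}$ counts points on a fiber product of two copies of $\tG$. We show that this fiber product is usually irreducible and apply (\ref{eq:weil_curve}). Obtaining quasirandomness from irreducibility in this way is a familiar device, see for instance \cite{TaoReg}. The difficulty is that $u$ and $u'$ are confined to $\mc C$, so they are not generic points of the plane.

We work over $\Fbar$ and identify directions with points of the line at infinity. The genus $\gamma$ of $\tG$ is at most $(d-1)(d-2)/2$. A map of smooth curves of degree at most $d<p$ is separable and tamely ramified. By Riemann--Hurwitz, a nonconstant map $\tG\to\PP^1$ of degree at most $d$ has at most $2\gamma-2+2d\le d^2-d$ ramification points. This applies to $\varphi_u$, whose degree is $d$ minus the multiplicity of $\Gamma$ at $u$.

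Each $P\in\tG$ is a branch of the projective closure of $\Gamma$, centered at a point $\bar P\in\PP^2$. All lines through $\bar P$ meet the branch with the same multiplicity $\mu_P$, except for its tangent, which meets it with higher multiplicity. The sum of $\mu_P$ over the branches at a point is the multiplicity of $\Gamma$ there. Since $\Gamma$ is irreducible and $d\ge2$, B\'ezout's theorem gives
\begin{equation}\label{eq:mult}
\sum_{\bar P\text{ at infinity}}\mu_P\le d,\qquad\qquad\sum_{\bar P=Q}\mu_P\le d-1\quad\text{for each }Q\in\PP^2.
\end{equation}

Call an affine line \textit{critical} if it passes through an affine singular point of $\Gamma$, or if it is tangent to some branch, possibly one at infinity.

\begin{lemma}\label{lem:critical}
There are at most $2d^2$ critical lines in each direction. If the line through $u$ in direction $m$ is not critical, then every ramification point $P$ of $\varphi_u$ above $m$ is centered at the point $m$ at infinity, and has ramification index $\mu_P$.
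\end{lemma}
\begin{proof}
There are at most $d^2$ singular points and at most $d$ branches at infinity. A smooth affine point whose tangent has direction $m$ is a ramification point of the linear projection along $m$. There are at most $d^2-d$ of these. This proves the first statement.

Let $\ell$ be the line through $u$ in direction $m$, and let $\varphi_u(P)=m$. If $\bar P=u$, then $\ell$ is the tangent of $P$, which is excluded. So $\bar P\ne u$, and the ramification index at $P$ is the intersection multiplicity of $P$ with $\ell$. As $\ell$ is not critical, this equals $\mu_P$, and $\mu_P=1$ when $\bar P$ is affine.
\end{proof}

Let $B$ be the set of points of $\mc C$ at infinity, so $|B|\le D$. Call $u\in U$ \textit{typical} if it is a smooth point of $\mc C$, and every critical line through $u$ with direction in $B$ is a component of $\mc C$. A line which is not a component meets $\mc C$ in at most $D$ points. So the number of points of $U$ which are not typical is at most
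\begin{equation}\label{eq:atypical}
D^2+D\cdot2d^2\cdot D\le3d^2D^2.
\end{equation}

\begin{lemma}\label{lem:no_factor}
Let $u$ be typical. Suppose $\varphi_u=\rho\circ\psi$, where $\psi:\tG\to X$ and $\rho:X\to\PP^1$ are maps of smooth irreducible projective curves. If $\rho$ is unramified outside $B$, then $\deg\rho=1$.
\end{lemma}
\begin{proof}
Suppose $a=\deg\rho\ge2$, and put $b=\deg\psi$. Let $e_z$ be the ramification index of $\rho$ at $z\in X$. Riemann--Hurwitz gives
\begin{equation}\label{eq:RH}
\sum_{z\in X}(e_z-1)\ge2a-2.
\end{equation}
Let $R$ be the set of ramification points $z$ of $\rho$ for which the line through $u$ in direction $\rho(z)$ is not critical. If $z\in R$, then $\varphi_u$ is ramified at every point of $\psi^{-1}(z)$, and the indices add up to $be_z$. By Lemma \ref{lem:critical} these points are centered at $\rho(z)$, and the indices are their multiplicities $\mu_P$. So (\ref{eq:mult}) gives
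\begin{equation}\label{eq:budget}
b\sum_{z\in R}e_z\le d,\qquad\qquad be_z\le d-1\quad\text{for each }z\in R.
\end{equation}

\par\textbf{Case 1:} $u\in\Gamma$.
Since $u$ is a smooth point of $\mc C$, we have $ab=d-1$, so $d\ge3$. Also $u$ lies on no linear component of $\mc C$, so $R$ contains every ramification point of $\rho$. As $e_z\le a$, (\ref{eq:RH}) forces $|R|\ge2$ and then $\sum_Re_z\ge2a$. Now (\ref{eq:budget}) gives $2(d-1)\le d$, a contradiction.

\par\textbf{Case 2:} $u\notin\Gamma$.
Here $ab=d$. The point $u$ lies on at most one linear component of $\mc C$, so the ramification points outside $R$ lie in one fiber of $\rho$. They contribute at most $a-1$ to (\ref{eq:RH}). Hence $R$ is nonempty and $\sum_Re_z\ge a-1+|R|$. The first inequality in (\ref{eq:budget}) says that $\sum_Re_z\le a$. Thus $R$ is a single point with $e_z=a$, which violates the second inequality.
\end{proof}

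\begin{proof}[Proof of Lemma \ref{lem:main}]
Call $(u,u')\in U^2$ \textit{good} if $u$ is typical and every common branch point of $\varphi_u$ and $\varphi_{u'}$ lies in $B$.

We first count the pairs which are not good. The map $\varphi_u$ has at most $d^2$ branch points. If one of them, $m\notin B$, is also a branch point of $\varphi_{u'}$, then $u'$ lies on a critical line in direction $m$ by Lemma \ref{lem:critical}. There are at most $2d^2$ such lines, and none is a component of $\mc C$. This leaves at most $2d^4D$ choices of $u'$ for each $u$. Together with (\ref{eq:atypical}), the number of pairs which are not good is $O(d^2D^3p)$.

Now let $(u,u')$ be good. The maps $\varphi_u$ and $\varphi_{u'}$ define finite separable extensions $E$ and $E'$ of the function field $E_0$ of $\PP^1$ over $\Fbar$. Embed both in a separable closure of $E_0$, and let $E''$ be the Galois closure of $E'$. It has the same branch points as $E'$. The field $E\cap E''$ is therefore unramified outside $B$, and it equals $E_0$ by Lemma \ref{lem:no_factor}. Because $E''$ is Galois over $E_0$, it is linearly disjoint from $E$. So $E\otimes_{E_0}E'$ is a field.

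The fiber product
\[
Y=\{(P,P')\in\tG\times\tG:\ \varphi_u(P)=\varphi_{u'}(P')\}
\]
is defined over $\F$. It is finite and flat over $\PP^1$, and over $\Fbar$ its generic fiber is the spectrum of that field. Hence $Y$ is geometrically integral. It is the pullback of the diagonal of $\PP^1\times\PP^1$. So if $k,k'\le d$ are the degrees of the two maps, adjunction on $\tG\times\tG$ gives
\[
p_a(Y)=1+kk'+(\gamma-1)(k+k')=O(d^3).
\]
By (\ref{eq:weil_curve}),
\[
\sum_{m\in\PP^1(\F)}(r_u(m)-1)(r_{u'}(m)-1)=\#Y(\F)-2\,\#\tG(\F)+p+1=O(d^3\sqrt p).
\]
For an arbitrary pair the same sum is $O(dp)$, because $r_u\le d$ and $\#\tG(\F)=O(p)$. Summing over all pairs, we obtain the bound
\[
O\bigl(p^2\cdot d^3\sqrt p+d^2D^3p\cdot dp\bigr).
\]
This is $O(d^3p^{5/2})$ since $D^3\le\sqrt p$.
\end{proof}

\section{Loose ends}\label{sec:loose}

\subsection{Directions missed by a cyclotomic set}
We prove (\ref{eq:count}). Write $U$ as in (\ref{eq:star}), and define $\lambda_j$ by (\ref{eq:lambda}). Discard the vertical direction and the slopes where some $\lambda_j$ vanishes. Any other slope $m$ is missed exactly when the sets $\lambda_j(m)\bar A_j$ partition $G$.

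Let $T:G^n\to\{0,1\}$ be the indicator of the tuples that give a partition. Its mean is $\delta$. It is unchanged when all coordinates are multiplied by the same element, so its Fourier expansion only involves tuples $(\chi_1,\dots,\chi_n)$ whose product is principal. Each nontrivial such tuple has at least two nonprincipal entries, and at most one $\lambda_j$ is constant. So (\ref{eq:weil_char}) applies to every nonconstant term of $T(\lambda_1(m),\dots,\lambda_n(m))$. Summing over $m$ gives (\ref{eq:count}).

\subsection{Proof of Theorem \ref{thm:main}}
The sharp bound on the index comes from the next lemma.

\begin{lemma}\label{lem:tiling}
Suppose that only the identity of $G$ preserves all of $\bar A_1,\dots,\bar A_n$. Then $\delta\le1/|G|$.
\end{lemma}
\begin{proof}
Let $\chi_1,\dots,\chi_r$ be the nonprincipal characters of $G$ for which some $c_{ij}=\sum_{t\in\bar A_j}\chi_i(t)$ is nonzero. Put $G_0=G$ and $G_i=G_{i-1}\cap\ker\chi_i$. Every element of $G_r$ preserves all the $\bar A_j$, so $G_r$ is trivial.

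Choose $s_1,\dots,s_n\in G$ independently and uniformly. If they give a partition, then all of the events
\[
\Omega_i=\Bigl\{\sum_jc_{ij}\chi_i(s_j)=0\Bigr\}
\]
occur. Fix $i$, and pick $j$ with $c_{ij}\ne0$. Condition on the coset $s_jG_{i-1}$ and on all the other coordinates. This decides $\Omega_1,\dots,\Omega_{i-1}$. It leaves $\chi_i(s_j)$ uniformly distributed on $[G_{i-1}:G_i]$ values, and at most one of them gives $\Omega_i$. Therefore
\[
\delta\le\prod_{i=1}^r[G_{i-1}:G_i]^{-1}=1/|G|.\qedhere
\]
\end{proof}

Suppose $M\ge\varepsilon p$. A line is cyclotomic of index $1$, so assume $U$ is not a line. For large $p$, Theorem \ref{thm:power} applies. Let $H$ be the group of all $t\in\F^\times$ that preserve every $A_j$, and let $L$ be its index. Characters of order at most $1/\varepsilon$ are trivial on $\lfloor1/\varepsilon\rfloor!$-th powers, so $L\le\lfloor1/\varepsilon\rfloor!$. By (\ref{eq:count}) and Lemma \ref{lem:tiling},
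\[
\varepsilon\le\frac Mp\le\frac1L+O_\varepsilon(p^{-1/2}).
\]
Since $L$ is an integer, this gives $L\le1/\varepsilon$ for large $p$. \qed

\subsection{Proof of Corollary \ref{cor:list}}
Fix any $\varepsilon>1/5$ and suppose $M\ge\varepsilon p$ with $p$ large. The hypothesis $N\le0.79p$ is covered by $\varepsilon=0.21$. Take $H$ to be the full stabilizer as above, so that $L\le4$. If $n=1$, then $U$ is a line.

Suppose $n=2$. The directions of $v_1,v_2$ are determined. The other $p-1$ directions correspond bijectively to the ratios $s=\lambda_2/\lambda_1\in\F^\times$, and a direction is missed exactly when $sA_2=\F^\times\setminus A_1$. At least one ratio has this property, so $A_1$ and $A_2$ both have stabilizer $H$. The ratios with this property then form a coset of $H$, and $M=(p-1)/L$.

Suppose $n\ge3$. The sizes of the sets $\bar A_j$ are $(1,1,1)$, $(2,1,1)$ or $(1,1,1,1)$. The tiling probabilities are $2/9$, $1/8$ and $3/32$ respectively, and only the first exceeds $1/5$. With (\ref{eq:count}) this gives the list.

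By Dirichlet's theorem, every family of nonempty subsets of $\Z/L\Z$ with total size $L$ arises from a cyclotomic set for infinitely many $p$. So each $1-\delta$ is a limit of $N/p$. This includes the value $1$, from the family $\{0,1\},\{0,2\}$ in $\Z/4\Z$. Conversely, by Theorem \ref{thm:main}, a limit smaller than $1-\varepsilon$ comes from one of the finitely many families with $L\le1/\varepsilon$, for any $\varepsilon>0$. We have found all the limits below $4/5$, and $4/5$ is given by (\ref{eq:megyesi}) with $L=5$. \qed

\begin{remark}
Two questions are left open. We have no reason to think that the exponent $7/8$ is optimal. Also, when $M/p$ tends to zero, Theorem \ref{thm:power} bounds the order of each character by $(p-1)/M$, but not the order of the group they generate. We do not know whether $U$ must be cyclotomic of index $O(p/M)$ in that whole range.
\end{remark}

\begin{thebibliography}{99}

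\bibitem{AP} Y. Aubry and M. Perret, \textit{A Weil theorem for singular curves}, in Arithmetic, Geometry and Coding Theory (Luminy, 1993), de Gruyter, 1996, 1--7.

\bibitem{BG} S. Ball and A. G\'acs, \textit{On the graph of a function over a prime field whose small powers have bounded degree}, European J. Combin. \textbf{30} (2009), 1575--1584.

\bibitem{CW} L. Carlitz and C. Wells, \textit{The number of solutions of a special system of equations in a finite field}, Acta Arith. \textbf{12} (1966), 77--84.

\bibitem{Cohen} A. Cohen, \textit{Fractal uncertainty for discrete two-dimensional Cantor sets}, Anal. PDE \textbf{18} (2025), 743--772; arXiv:2206.14131.

\bibitem{EP} Ph. Ellia and Ch. Peskine, \textit{Groupes de points de $\mathbf P^2$: caract\`ere et position uniforme}, in Algebraic Geometry (L'Aquila, 1988), Lecture Notes in Math. 1417, Springer, 1990, 111--116.

\bibitem{Gacs} A. G\'acs, \textit{On a generalization of R\'edei's theorem}, Combinatorica \textbf{23} (2003), 585--598.

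\bibitem{LZ} Z. Li and H. Zhang, \textit{Discrete FUP for Cantor sets in higher dimension}, arXiv:2612.01951.

\bibitem{LS} L. Lov\'asz and A. Schrijver, \textit{Remarks on a theorem of R\'edei}, Studia Sci. Math. Hungar. \textbf{16} (1981), 449--454.

\bibitem{MZ} A. M. Masuda and M. E. Zieve, \textit{Permutation binomials over finite fields}, Trans. Amer. Math. Soc. \textbf{361} (2009), 4169--4180.

\bibitem{Redei} L. R\'edei, \textit{L\"uckenhafte Polynome \"uber endlichen K\"orpern}, Birkh\"auser, 1970.

\bibitem{TaoUP} T. Tao, \textit{An uncertainty principle for cyclic groups of prime order}, Math. Res. Lett. \textbf{12} (2005), 121--127.

\bibitem{TaoReg} T. Tao, \textit{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. \textbf{10} (2015), 22--98.

\bibitem{Weil} A. Weil, \textit{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

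\end{thebibliography}
\end{document}
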